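# A sharp Erdős–McKay theorem, and induced subgraph sizes beyond Ramsey graphs

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

For a graph $G$, let $\Phi(G)=\{e(G[U]):U\subseteq V(G)\}$, and let $\hom(G)$ be the largest size of a clique or independent set. An $n$-vertex graph is *$C$-Ramsey* if $\hom(G)\le C\log_2 n$. All other logarithms are natural.

Erdős and McKay [3] conjectured that $\Phi(G)\supseteq\{0,1,\dots,\Omega_C(n^2)\}$ for every $C$-Ramsey graph. The main previous results for such graphs are as follows.

- Alon, Krivelevich and Sudakov [1] proved that $\Phi(G)$ contains all integers in $[0,n^{\alpha}]$, for some $\alpha=\alpha(C)>0$.
- Narayanan, Sahasrabudhe and Tomon [11] proved that $|\Phi(G)|\ge n^{2-o(1)}$.
- Kwan and Sudakov [10] improved this to $|\Phi(G)|=\Omega(n^2)$.
- Kwan, Sah, Sauermann and Sawhney [8] proved the conjecture. They showed that $\Phi(G)$ contains all integers in $[0,(1-o(1))e(G)]$. To our knowledge this is the best previous result.

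We replace the error $o(n^2)$ in [8] by one of optimal order. Put
$$\ell(n)=\frac{n^{5/3}}{(\log n)^{1/3}}.$$

**Theorem 1.**
(a) *For every $C>0$ there is $K$ such that, for all large $n$ and every $n$-vertex $C$-Ramsey graph $G$, the set $\Phi(G)$ contains every integer in $[0,\,e(G)-K\ell(n)]$.*

(b) *There is $c>0$ such that, for all large $n$, some $n$-vertex $3$-Ramsey graph has $|\Phi(G)|\le e(G)-c\,\ell(n)$.*

We also show that the asymptotic count of sizes needs far less than the Ramsey hypothesis.

**Theorem 2.** *Fix $\delta\in(0,1)$ and let $n$ be large. If $G$ has $n$ vertices and $\hom(G)\le n^{1-\delta}$, then $\Phi(G)$ contains every integer in*
$$\big[\,n^{-\delta/200}e(G),\ (1-n^{-\delta/200})e(G)\,\big].$$
*In particular, $|\Phi(G)|=(1-o(1))e(G)$.*

A graph is *uniformly $\varepsilon$-dense* if every set of at least $n^\varepsilon$ vertices has edge density in $[\varepsilon,1-\varepsilon]$. It was conjectured in [11] that such graphs have $|\Phi(G)|=n^{2-o(1)}$. They satisfy $\hom(G)\le\sqrt n$, so Theorem 2 proves this conjecture in a stronger form, for every $\varepsilon$.

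**Results used.** Apart from standard probabilistic inequalities, we use two published theorems, both only for Theorem 1(a). One is the theorem of [1] stated above. The other is the Erdős–Szemerédi theorem [5]: every sufficiently large $C$-Ramsey graph has edge density in $[\varepsilon,1-\varepsilon]$, where $\varepsilon=\varepsilon(C)>0$. We do not use [8], so we also obtain a new proof of the Erdős–McKay conjecture. We do not recover the point-probability estimates of [8].

**Method and credits.** Section 2 builds an absorber that corrects any error up to a small power of $n$. Sections 3 and 4 show that a target can be approximated to this accuracy, by induction on scales. Section 5 bridges the jump of order $n$ caused by deleting one vertex. In a Ramsey graph this takes $k$ vertices, where $k^{3/2}\sqrt{\log n}\approx n$, which explains the term $\ell(n)\approx kn$.

Correcting errors with geometrically growing increments goes back to [1]. We use diverse neighbourhoods as in [2], and we pigeonhole the degrees of vertices and of pairs as in [11, 10]. Robust rank was used for Ramsey graphs in [9, 8]. Section 3 uses Halász's Fourier argument [6] and differencing in the spirit of [7]. Lemma 9 adapts the discrepancy argument of [4].

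**Notation.** Throughout, $G$ has vertex set $V$ and adjacency matrix $A$, the number $n=|V|$ is large, and $h=\hom(G)$. We write $\mathbf 1_U$ and $\mathbf 1_v$ for indicator vectors. Put $F(p)=\frac12p^TAp$. Then $F(\mathbf 1_U)=e(G[U])$ and
$$F(p+y)=F(p)+y^TAp+F(y).$$
On $[0,1]^V$, the function $F$ is affine in each coordinate $p_v$, with slope $(Ap)_v\in[0,n]$.

For $g\in\mathbb R^V$, let $\operatorname{osc}_Xg=\max_Xg-\min_Xg$. A *switch* is a nonzero vector in $\{-1,0,1\}^V$ with coordinate sum zero. Vertices $x,y$ are *$d$-separated on $W$* if $A(\mathbf 1_x-\mathbf 1_y)$ has at least $d$ odd entries and at least $d$ even entries on $W$.

## 2. Absorbers

**Lemma 3.** *Let $T\ge1$ be an integer and let $|W|\ge64Th$. There are $i\ge5$ and $d\ge T$ with $id\ge|W|/(32\log n)$ such that $W$ contains $i$ vertices that are pairwise $d$-separated on $W$.*

*Proof.* Let $W_0=W$. Given $W_{j-1}$, choose if possible a vertex $x_j\in W$ whose row of $A$ takes each of the values $0,1$ at least $T$ times on $W_{j-1}$. Delete the smaller of these two level sets, of size $d_j$, to obtain $W_j$. The rows of all earlier vertices are constant on $W_{j-1}$, so $x_j$ is $d_j$-separated from each of them.

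When the process stops, every remaining vertex has fewer than $T$ neighbours or fewer than $T$ non-neighbours among the remaining vertices. By greedy colouring, at most $2Th\le|W|/32$ vertices remain.

Each step deletes at most half of the current set, so any four steps delete at most $15|W|/16$ vertices. Let $d_{(1)}\ge d_{(2)}\ge\cdots$ be the decreasing rearrangement of the $d_j$. Then $\sum_{i\ge5}d_{(i)}\ge|W|/32$. Hence $d_{(i)}\ge|W|/(32i\log n)$ for some $i\ge5$. Take the $i$ vertices with the largest $d_j$. ∎

**Lemma 4.** *Let $T\ge8$ be an integer, $X,Y\subseteq V$, and $g\in\mathbb R^V$. Suppose that*
$$\operatorname{osc}_Xg\le D,\qquad 0<|X|\le D,\qquad |X|^3\ge D^2Th\log^4n.\tag{1}$$
*Then there is a switch $z$, supported on at most four vertices of $X$, such that:*

- *$Az$ vanishes on at least $|X|/45$ vertices of $X$ and on at least $|Y|/45$ vertices of $Y$;*
- *$Az$ is odd on at least $\max(T,8|z\cdot g|)$ vertices of $X$.*

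*Proof.* We may assume $Y\neq\emptyset$. Put $\rho=D/|X|$ and $M=128Th$. Sort $X$ by $g$ and cut it into $\lfloor|X|/M\rfloor=\Omega(\rho^2\log^4n)$ disjoint windows of $M$ consecutive vertices. At least half of the windows $W$ have $\operatorname{osc}_Wg\le4\rho M$.

In each such window, apply Lemma 3 with $2T$, sort the resulting vertices by $g$, and split them into groups of five. Some group consists of five vertices, pairwise $d_W$-separated on $W$ with $d_W\ge2T$, whose $g$-values differ by $O(\rho d_W\log n)$.

For each $(s,s')\in X\times Y$, two of the five rows agree at both $s$ and $s'$. So some pair $x,y$ does this for at least a tenth of $X\times Y$. Put $z_W=\mathbf 1_x-\mathbf 1_y$. Then $Az_W$ vanishes on at least a tenth of $X$ and a tenth of $Y$.

Keep $\Omega(\rho^2\log^3n)$ windows with $d\le d_W<2d$, for a common $d\ge2T$. For some positive integer $L=O(\rho\log n)$, they all satisfy $|z_W\cdot g|\le Ld/16$. Pigeonholing again leaves $\Omega(\rho\log^2n)\ge10L$ windows whose values $z_W\cdot g$ lie in an interval of length $d/16$. Join two of these windows if $A(z_W-z_{W'})$ is odd on fewer than $d/2$ vertices of $X$.

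Suppose some $W$ has at least $L$ neighbours. Then $Az_W$ is odd on at least $d/2$ vertices of each neighbouring window, and so on at least $Ld/2$ vertices in total. Thus $z=z_W$ works.

Otherwise there are ten pairwise non-adjacent windows. For each $(s,s')\in X\times Y$, two of the ten vectors $Az_W\in\{-1,0,1\}^V$ agree at both $s$ and $s'$. So some two windows $W,W'$ do this for at least $1/45$ of $X\times Y$. Take $z=z_W-z_{W'}$. Then $|z\cdot g|\le d/16$, and $Az$ is odd on at least $d/2$ vertices of $X$. ∎

Let $X,Y$ be disjoint. An *absorber for $(X,Y)$* consists of a vector $p\in\{0,\frac12,1\}^V$ and switches $z_1,\dots,z_t$, each supported on at most four vertices, such that:

- the supports are disjoint from each other and from $X\cup Y$;
- $p$ equals $\frac12$ exactly on $X$ and on the supports;
- each $Az_i$ vanishes on $X\cup Y$, and $z_i^TAz_j=0$ for $i\ne j$;
- the numbers $a_i=z_i^TAp$ are positive integers with $a_i\le1+\sum_{j<i}a_j$.

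We allow $t=0$. The *range* of the absorber is $R=\sum a_i$, and its *offset* is $\kappa=\frac14\sum F(z_i)$. Note that $|\kappa|\le t\le R$. Absorbers have the following property.

> **(A)** If $q$ agrees with $p$ off $X\cup Y$ and is $0/1$-valued on $X\cup Y$, then $\Phi(G)$ contains every integer within $R/2$ of $F(q)+\kappa$.

Indeed, for $\xi\in\{\pm1\}^t$ the vector $q+\frac12\sum\xi_iz_i$ is $0/1$-valued, and $F$ takes the value $F(q)+\kappa+\frac12\sum\xi_ia_i$ there. The subset sums of the $a_i$ are exactly $0,1,\dots,R$.

**Lemma 5.** *Take an absorber for $(X,Y)$ of range $R$. Suppose that (1) holds with $g=Ap$ and an integer $T\ge 8$, and let $z$ be given by Lemma 4. Put*
$$N=\{v\in X\setminus\operatorname{supp}z:(Az)_v\ne0\},\quad X'=X\setminus(N\cup\operatorname{supp}z),\quad Y'=\{v\in Y:(Az)_v=0\}.$$
*Then $|N|\ge T/2$, $|X'|\ge|X|/50$ and $|Y'|\ge|Y|/50$. After changing $p$ on $N$, we can append $z$ to obtain an absorber for $(X',Y')$ with*
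$$a_{t+1}=\min(R+1,\lfloor|N|/4\rfloor).$$

*Proof.* The size bounds follow from Lemma 4, since $|X|\ge\log^4n$. So does the bound $|N|\ge4|z^TAp|$. As $z$ is supported in $X$, we have $z_i^TAz=0$ for all $i$. Changing $p$ on $N$ does not affect $a_1,\dots,a_t$.

Let $p'$ be obtained from $p$ by assigning values in $\{0,1\}$ on $N$. The vector $q=p'+\frac12(z+\sum z_i+\mathbf 1_{X'})$ is integral. Hence $z^TAp'=z^TAq-F(z)$ is an integer. Moreover,
$$z^TAp'=z^TAp+\tfrac12\sum_{v\in N}\pm|(Az)_v|,$$
where the signs can be chosen freely. The numbers $|(Az)_v|$ lie in $\{1,2\}$, and at least one equals $1$. So the attainable values are consecutive integers. They include every integer within $|N|/2$ of $z^TAp$, and hence every integer in $[0,|N|/4]$. ∎

In a sparse set this gives absorbers of nearly linear range. From now on put
$$\eta=(\log n)^{-2}.$$

**Lemma 6.** *Let $|X|=m$ with $m^3\ge n^2h\log^5n$. Suppose that $G[X]$ or its complement has maximum degree at most $4\eta m$. Let $p_0$ equal $\frac12$ on $X$ and be $0/1$-valued elsewhere. Then there is an absorber for some $(X',\emptyset)$, with $X'\subseteq X$ and $|X'|=(1-o(1))m$, whose range lies in $[m/\log n,\,3m/\log n]$ and whose vector agrees with $p_0$ off $X$.*

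*Proof.* Start with $p_0$ and no switches. Apply Lemma 5 with $T=8$ and $D=n$ until the range first reaches $m/\log n$. It is then at most $3m/\log n$. Condition (1) holds while at least $m/2$ vertices remain.

Since $z$ has sum zero, each vertex of $N$ is joined to $\operatorname{supp}z$ in whichever of $G[X]$ and its complement is sparse. So every step removes $O(\eta m)$ vertices. There are $O(\log n)$ steps with $a_{t+1}=R+1$. Every other step removes at most $|N|+4\le11a_{t+1}$ vertices. Thus at any time only $O(m/\log n)$ vertices have been removed, and the process finishes. ∎

## 3. Approximation by quadratic polynomials

For a $k\times k$ matrix $B$, let $\pi_r(B)$ be the probability that $(B_{i_sj_t})_{s,t\le r}$ is nonsingular, where the $2r$ indices are independent and uniform.

**Lemma 7.** *For every $\alpha>0$ there are $r\in\mathbb N$ and $\gamma\in(0,10^{-3}]$ such that the following holds for large $k$. Let $B$ be a symmetric integer $k\times k$ matrix with zero diagonal, with all $|B_{ij}|\le k^\gamma$ and with $\pi_r(B)\ge k^{-\gamma}$. Then there is a number $c(B)$, with $|c(B)|\le2k^{1.4}$, such that whenever $\|a\|_\infty\le k^{1.2}$ and $|y-c(B)|\le k^{1.4}$, some $\xi\in\{\pm1\}^k$ satisfies*
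$$\left|\tfrac12\xi^TB\xi+a\cdot\xi-y\right|\le k^\alpha.$$

It matters that $c(B)$ does not depend on $a\in\mathbb R^k$.

*Proof.* The case $\alpha=3$ is trivial. So it suffices to assume the statement for $\alpha$, with constants $r,\gamma$, and to prove it for $0.9\alpha$. The new constants will be
$$r_0=r+2d,\qquad\gamma_0=\gamma/16,\qquad\text{where }d=\lceil32/\gamma\rceil.$$
Let $B$ satisfy the hypotheses with $r_0,\gamma_0$. Put
$$\rho=k^{-\gamma_0},\qquad b=\lfloor k^{\gamma/4}\rfloor,\qquad k'=\lfloor k^{0.9}\rfloor,\qquad Q(x)=\tfrac12x^TBx.$$
Implied constants depend only on $\alpha$.

**Step 1: a large value of $Q$.** A proportion $\Omega(\rho)$ of the entries of $B$ are nonzero. By averaging, there are disjoint sets $I,J$ of size $s=\lfloor k^{0.99}\rfloor$ such that $I\times J$ contains $\Omega(\rho s^2)$ nonzero entries. Say $n_j$ of them lie in column $j$. For a random sign vector $\xi$ on $I$, Khintchine's inequality gives
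$$\mathbb E\sum_{j\in J}|(B\xi)_j|\ge\sum_j\sqrt{n_j/3}\ge\sum_j\frac{n_j}{\sqrt{3s}}=\Omega(\rho s^{3/2})\ge4k^{1.4}.$$
So there are sign vectors $\xi$ on $I$ and $\xi'$ on $J$, extended by zero, with
$$Q(\xi+\xi')-Q(\xi-\xi')=2\xi^TB\xi'\ge8k^{1.4}.$$
Hence some sign vector $\zeta$ on $I\cup J$ has $|Q(\zeta)|\ge4k^{1.4}$. Negating $B,a,y$ if necessary, assume $Q(\zeta)\ge4k^{1.4}$, and set $c(B)=2k^{1.4}$.

Now fix $a$ and $y\in[k^{1.4},3k^{1.4}]$. Let $H=[k]\setminus(I\cup J)$. The principal submatrix on $H$ has $\pi_{r_0}\ge\rho-O(k^{-0.01})\ge\rho/2$.

**Step 2: vectors nearly orthogonal to $a$.** Define a distribution $\nu$ as follows. Draw $b$ independent uniform elements of $H$, and call the set they form the *block*. Choose a uniform subset $S$ of the block. Then choose $S'$ uniformly among the subsets of the block with $\lfloor a\cdot\mathbf 1_{S'}\rfloor=\lfloor a\cdot\mathbf 1_S\rfloor$. Output $z=\mathbf 1_S-\mathbf 1_{S'}$. We always have $|a\cdot z|\le1$.

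*Claim. Let $q\in\{r+d,r+2d\}$, and let $L$ be an integer matrix with $k$ columns. Suppose that $q$ columns, drawn independently and uniformly from $H$, are linearly independent with probability $\Omega(\rho)$. Then for independent $z_1,\dots,z_{q-d}\sim\nu$, the vectors $Lz_i$ are linearly independent with probability $1-o(1)$.*

It suffices to show that $\mathbb P(Lz\in E)=o(1)$, uniformly over rational subspaces $E$ of dimension less than $q-d$. Apply an integer matrix with kernel $E$ to the columns of $L$, obtaining integer vectors $v_i$.

The images of any $q$ linearly independent columns include $d$ linearly independent vectors. By symmetry, $d$ random vectors $v_i$ with $i\in H$ are linearly independent with probability $\Omega(\rho)$. Split the $b$ draws into groups of size $d$. We have $b^2=o(k)$ and $\rho b=\Omega(k^{3\gamma/16})$. So with probability $1-o(1)$, the draws are distinct and include $t=\lceil k^{\gamma/8}\rceil$ groups $\Gamma_1,\dots,\Gamma_t$, each indexing linearly independent vectors.

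Fix such a block. For any vector $v$, Fourier inversion on the torus and Hölder's inequality give
$$\mathbb P\Big(\sum_{i\in S}v_i=v\Big)\le\int\prod_{j=1}^t\prod_{i\in\Gamma_j}|\cos(\pi v_i\cdot\theta)|\,d\theta\le\Big(\int_0^1|\cos\pi x|^t\,dx\Big)^d\le t^{-d/2}\le k^{-2}.$$
Here we used that $(v_i\cdot\theta)_{i\in\Gamma_j}$ is uniform on $(\mathbb R/\mathbb Z)^d$.

The subsets of the block fall into at most $bk^{1.2}+2$ classes according to $\lfloor a\cdot\mathbf 1_S\rfloor$. Given a set $S$ in a class $\mathcal C$, the probability that $\sum_{S'}v_i=\sum_Sv_i$ is at most $k^{-2}/\mathbb P(\mathcal C)$. Averaging over $S$ bounds the probability of $Lz\in E$, for this block, by $(bk^{1.2}+2)k^{-2}=o(1)$. This proves the Claim.

**Step 3: the rank survives.** Choose $j_1,\dots,j_{r_0}\in H$ independently and uniformly. With probability $\Omega(\rho)$, the matrix formed by these rows of $B$ satisfies the hypothesis of the Claim with $q=r_0$. So for independent $z_1,\dots,z_{r+d}\sim\nu$, the $(r+d)\times r_0$ matrix $((Bz_i)_{j_l})$ has rank $r+d$ with probability $\Omega(\rho)$. By symmetry, its first $r+d$ columns are linearly independent with probability $\Omega(\rho)$.

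It follows that, with probability $\Omega(\rho)$, the matrix with rows $z_i^TB$ satisfies the hypothesis of the Claim with $q=r+d$. Apply the Claim again, with fresh samples $z'_1,\dots,z'_r$, and use the symmetry among the $z_i$. We find that $(z_i^TBz'_j)_{i,j\le r}$ is nonsingular with probability $\Omega(\rho)$.

Now sample $z_1,\dots,z_{k'}\sim\nu$ independently. Replace by zero every sample whose block meets another block. For a given sample this has probability $O(k'b^2/k)=o(\rho)$. Define $B'_{ij}=z_i^TBz_j$ for $i\ne j$, and $B'_{ii}=0$. Then $\mathbb E\,\pi_r(B')=\Omega(\rho)$.

Fix an outcome with $\pi_r(B')\ge(k')^{-\gamma}$. We also have $|B'_{ij}|\le b^2k^{\gamma_0}\le(k')^\gamma$. So the induction hypothesis applies to $B'$ and provides $c(B')=o(k^{1.4})$.

**Step 4: choosing the signs.** Put $P(x)=Q(x)+a\cdot x$ and $\mu=\sum Q(z_i)$, so that $|\mu|\le k$. Let $\Theta$ be the set of vectors that vanish on the supports of the $z_i$ and are $\pm1$ elsewhere.

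The average of $P$ over $\Theta$ is $0$. Its average over the members equal to $\pm\zeta$ on $I\cup J$ is $Q(\zeta)\ge4k^{1.4}$. Flipping one sign changes $P$ by at most $4k^{1.2}$. Since $y-\mu-c(B')\in[0,4k^{1.4}]$, some $\theta\in\Theta$ satisfies
$$|y-\mu-P(\theta)-c(B')|\le4k^{1.2}\le(k')^{1.4}.$$
For $\xi\in\{\pm1\}^{k'}$, the vector $\theta+\sum\xi_iz_i$ lies in $\{\pm1\}^k$, and
$$P\Big(\theta+\sum\xi_iz_i\Big)=P(\theta)+\mu+\tfrac12\xi^TB'\xi+a'\cdot\xi,\qquad a'_i=a\cdot z_i+z_i^TB\theta.$$
Here $|a'_i|\le1+bk^{1+\gamma_0}\le(k')^{1.2}$. By induction, some $\xi$ brings this value within $(k')^\alpha\le k^{0.9\alpha}$ of $y$. ∎

## 4. Intervals from a set of intermediate density

**Proposition 8.** *Fix $0<\lambda\le1/100$. Let $X,Y$ be disjoint, with $m=|X|\ge n^{0.55}$. Let $p_0$ equal $\frac12$ on $X$ and be $0/1$-valued elsewhere. Let $D\ge m$ satisfy $\operatorname{osc}_X(Aq)\le D$ for every $q\in[0,1]^V$ agreeing with $p_0$ off $X\cup Y$. Suppose that:*

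(i) *every subset of $X$ with at least $mn^{-2\lambda}$ vertices has edge density in $[\eta,1-\eta]$;*

(ii) *$D\le m^{1.2}n^{-2\lambda}$ and $D^2h\le m^3n^{-4\lambda}$.*

*Then there are $Y'\subseteq Y$ with $|Y'|\ge n^{-\lambda}|Y|$, a vector $p\in[0,1]^V$ agreeing with $p_0$ off $X$, and a number $c$ with $|c|\le m^{3/2}$, with the following property. If $q$ agrees with $p$ off $Y'$ and is $0/1$-valued on $Y'$, then $\Phi(G)$ contains every integer within $2D$ of $F(q)+c$.*

*Proof.* **The absorber.** Put $t=\lfloor(\lambda/4)\log n\rfloor$ and $T=2^{t+3}$. Starting from $p_0$, apply Lemma 5 $t$ times. We have $50^t=o(n^\lambda)$ and $T\log^4n\le n^\lambda$, so (ii) guarantees (1) at every step. Each step has $|N|/4\ge2^t$, so $a_i=2^{i-1}$.

We obtain an absorber for some $(X',Y')$, with vector $p$, offset $\kappa$ and range $R=2^t-1\ge n^{\lambda/6}$. If $|X'|$ is odd, remove one vertex from $X'$ and set its coordinate to zero. Thus $|X'|=2k\ge mn^{-\lambda}$ and $|Y'|\ge n^{-\lambda}|Y|$.

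**The rank condition.** Let $r,\gamma$ be given by Lemma 7 for $\alpha=\lambda/7$. A *random difference* in a set $U$ is a vector $\mathbf 1_u-\mathbf 1_{u'}$ with $u,u'\in U$ independent and uniform. We first show that independent random differences $w,w'$ in any $U\subseteq X$ with $|U|\ge mn^{-2\lambda}$ satisfy
$$\mathbb P(w^TAw'\ne0)=\Omega(\eta^4).\tag{2}$$

Draw $v_1,\dots,v_8\in U$ independently, and write $e_{ij}=A_{v_iv_j}$. By (i), with probability $\Omega(\eta^4)$ we have $e_{12}=e_{34}=1$ and $e_{56}=e_{78}=0$. On this event, suppose that for every four distinct indices, the three perfect matchings on them have the same $e$-sum. Then $e_{13}=e_{23}=1$ and $e_{57}=e_{67}=0$. Consequently
$$e_{15}+e_{26}=e_{15}+e_{37}=e_{26}+e_{37}=1,$$
which is impossible by parity. So one of boundedly many alternating sums is nonzero. Each is distributed as $w^TAw'$, and (2) follows.

Now draw independent random differences $w_1,w'_1,\dots,w_r,w'_r$ in $X'$. Given the first $j<r$ pairs, there is a set $U\subseteq X'$ of at least $|X'|/16^j\ge mn^{-2\lambda}$ vertices with identical adjacencies to all vertices drawn so far. With probability $\Omega(1)$, the next four vertices lie in $U$. In that case $Aw_{j+1}$ and $Aw'_{j+1}$ vanish on all earlier vertices. By (2), the matrix $(w_i^TAw'_j)_{i,j\le r}$ is therefore diagonal and nonsingular with probability $\Omega(\eta^{4r})$.

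Next take a uniformly random oriented perfect matching of the set $X'$, and now let $w_1,\dots,w_k$ denote its differences. Put $B_{ij}=w_i^TAw_j$ for $i\neq j$, and $B_{ii}=0$. Then $|B_{ij}|\le2$ and $\mathbb E\,\pi_r(B)\ge\Omega(\eta^{4r})-O(1/k)$. Fix a matching with $\pi_r(B)\ge k^{-\gamma}$.

**Conclusion.** Put $\mu=\sum F(w_i)$ and $c=\kappa+(\mu+c(B))/4$. Then $|c|\le m^{3/2}$. For $q$ as in the statement and $\xi\in\{\pm1\}^k$,
$$4F\Big(q+\tfrac12\sum\xi_iw_i\Big)=4F(q)+\mu+\tfrac12\xi^TB\xi+\sum_i2(w_i^TAq)\xi_i.$$
By (ii), the linear coefficients have absolute value at most $2D\le k^{1.2}$.

Let $x$ be an integer within $2D$ of $F(q)+c$. Then $y=4(x-\kappa-F(q))-\mu$ is within $8D\le k^{1.4}$ of $c(B)$. Lemma 7 gives $q'=q+\frac12\sum\xi_iw_i$ with $|F(q')+\kappa-x|\le n^{\lambda/7}\le R/2$. By (A), $x\in\Phi(G)$. ∎

## 5. Coarse adjustment

**Lemma 9.** *Let $W$ have even size $M$, and suppose that any $M/2$ of its vertices include two that are $T$-separated on $W$. Let $0<k\le M/2$ satisfy $kT/M\ge\log^2n$. Then there are switches $u,v$ with disjoint supports in $W$, each of size at most $2k$, such that*
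$$u^TAv\ge c_0\,k\sqrt{(kT/M)\log(M/k)},$$
*where $c_0>0$ is an absolute constant.*

*Proof.* Greedily choose at least $M/4$ disjoint $T$-separated pairs $x_j,y_j$. Put $\phi_j=A(\mathbf 1_{x_j}-\mathbf 1_{y_j})$. Let $\sigma_j\ge T$ be the size of the smaller parity class of $\phi_j$ on $W$.

In a random perfect matching of the set $W$, the number of edges crossing between these parity classes is at most $\sigma_j$ and has mean at least $\sigma_j/2$. So it is at least $T/4$ with probability at least $1/3$. Fix a matching for which this holds for at least $M/12$ indices $j$, and call these indices *good*.

Put $\theta=k/M$. Let $u=\sum\epsilon_{ab}(\mathbf 1_a-\mathbf 1_b)$, summed over the matching edges $ab$. The coefficients are independent, equal to each of $\pm1$ with probability $\theta/2$ and to $0$ otherwise. By Chernoff's bound, $|\operatorname{supp}u|>2k$ with probability at most $e^{-k/6}=o(1/M)$.

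Fix a good $j$. With probability at least $1/4-o(1)$, the vector $u$ vanishes at $x_j,y_j$ and at least $N=\lceil\theta T/8\rceil$ crossing edges have nonzero coefficients. Condition on any such support. Then $\phi_j\cdot u$ is a sum of $N$ independent signs plus an independent symmetric variable.

By the standard lower bound for binomial tails, a sum of $N$ independent signs is at least $s\sqrt N$ with probability $\Omega(e^{-C_0s^2})$ for $0\le s\le\sqrt N/4$, where $C_0$ is absolute. Take $s^2=\log(1/\theta)/C_0$. Then with probability $\Omega(\theta)$,
$$u_{x_j}=u_{y_j}=0\quad\text{and}\quad\phi_j\cdot u\ge s\sqrt N.$$
So for some $u$ with $|\operatorname{supp}u|\le2k$, this holds for $\Omega(k)$ indices $j$. Let $v$ be the sum of $\mathbf 1_{x_j}-\mathbf 1_{y_j}$ over $\Omega(k)$, but at most $k$, of these indices. ∎

**Lemma 10.** *Let $u,v$ be switches with disjoint supports and $u^TAv\ge2n$. Let $S$ be the union of their supports. A* filling *of a vector is obtained by replacing its coordinates on $S$ with $|S|/2$ ones and $|S|/2$ zeros.*

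*Let $q_0,\dots,q_s\in[0,1]^V$ be such that consecutive vectors differ in one coordinate. Suppose that $F\ge y$ at some filling of $q_0$, that $F\le y$ at some filling of $q_s$, and that $\operatorname{osc}_S(Aq)\le D$ for every filling $q$ of every $q_i$. Then some filling $q$ of some $q_i$ has $|F(q)-y|\le D+1$.*

*Proof.* Let $f_i^-$ and $f_i^+$ be the minimum and maximum of $F$ over the fillings of $q_i$. Consider the four fillings equal to $\frac12(\mathbf 1_S\pm u\pm v)$ on $S$. The alternating sum of their $F$-values is $u^TAv$, so $f_i^+-f_i^-\ge n$. Also $|f_i^--f_{i-1}^-|\le n$. Hence the first $i$ with $f_i^-\le y$ also has $f_i^+\ge y$.

Pass from a minimising to a maximising filling of this $q_i$ by swaps $q\mapsto q-\mathbf 1_a+\mathbf 1_b$. A swap changes $F$ by $(Aq)_b-(Aq)_a-A_{ab}$, which has absolute value at most $D+1$. ∎

## 6. Proof of Theorem 1

### Part (a)

We first prove the following statement for $C$-Ramsey graphs.

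> $(*)$ There is $K_0=K_0(C)$ such that $\Phi(G)$ contains every integer $x$ with $K_0\ell(n)\le e(G)-x\le n^{1.68}$.

By the Erdős–Szemerédi theorem, there is $\varepsilon=\varepsilon(C)>0$ such that every set of at least $\sqrt n$ vertices has density in $[\varepsilon,1-\varepsilon]$. In particular, at least $\varepsilon n/3$ vertices have degree at least $\varepsilon n/2$. Sorting them by degree gives a set $Z$ of $\lceil n^{0.7}\rceil$ such vertices whose degrees differ by $O(n^{0.7})$. So for some $D=\Theta(n^{0.7})$, we have $\operatorname{osc}_Z(Aq)\le D$ whenever $q\in[0,1]^V$ equals $1$ off $Z$.

Split $Z$ into $X$ and $Y$, with $m=|X|=\lceil n^{0.6}\rceil$. Let $p_0$ be $\frac12$ on $X$ and $1$ elsewhere. Proposition 8 applies with $\lambda=10^{-3}$ and gives $Y',p,c$. Choose $W\subseteq Y'$ of even size $M\ge n^{0.69}$.

We check the hypothesis of Lemma 9 with $T=\varepsilon M/20$. Given $M/2$ vertices of $W$, pick one of them, $x_1$. Its row is constant on a subset $W_1$ of at least $M/4$ of these vertices. Some $x_2\in W_1$ has at least $T$ neighbours and at least $T$ non-neighbours in $W_1$. Otherwise at least half of $W_1$ would span a graph of density less than $\varepsilon$ or greater than $1-\varepsilon$. The vertices $x_1,x_2$ are then $T$-separated on $W$.

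Apply Lemma 9 with $k=K_1\ell(n)/n$. Since $M/k\ge n^{0.02}$, we get
$$u^TAv\ge c_0\sqrt{\varepsilon/1000}\;K_1^{3/2}n\ge2n$$
for a suitable $K_1=K_1(C)$. The union $S$ of the supports has at most $4k$ vertices. Put $K_0=5K_1$.

Start with $q_0=p$, and change the coordinates in $Y'\setminus S$ from $1$ to $0$ one at a time. Since $nm+|c|=o(\ell(n))$, every filling of $q_0$ has
$$F\ge e(G)-n(m+4k)\ge x-c.$$
The set $Y'\setminus S$ meets $\Omega(n^{1.69})$ edges, so every filling of the last vector has $F\le x-c$. Lemma 10 gives $q$ with $|F(q)+c-x|\le D+1$. Proposition 8 now gives $x\in\Phi(G)$, proving $(*)$.

To finish, let $\alpha=\alpha(C)$ be as in [1], and put $K=K_0(2C/\alpha)$. By [1], we need only consider $n^\alpha<x\le e(G)-K\ell(n)$. Let $G_j$ be the subgraph induced by the first $j$ vertices. Take the least $j\ge2$ with $e(G_j)-x\ge K\ell(j)$. Then $j\ge\sqrt x\ge n^{\alpha/2}$, so $G_j$ is $(2C/\alpha)$-Ramsey. By minimality,
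$$e(G_j)-x\le K\ell(j-1)+j\le j^{1.68}.$$
Applying $(*)$ to $G_j$ gives $x\in\Phi(G)$. ∎

### Part (b)

First let $n$ be even. Split the vertices into $n/2$ pairs. Between every two pairs, independently place one of the two perfect matchings, chosen uniformly. The resulting graph is $(n/2-1)$-regular.

A clique or independent set with at least three vertices contains none of the pairs. The usual first-moment bound therefore gives $\hom(G)\le2\log_2n$ with probability $1-o(1)$.

For a $k$-set $S$, the mean of $e(G[S])$ lies in $[\frac12\binom k2-\frac k4,\frac12\binom k2]$. By Hoeffding's inequality, a deviation from the mean exceeding $k^{3/2}\sqrt{\log n}$ has probability at most $2n^{-4k}$. By a union bound, we can fix a $2$-Ramsey outcome in which, for every $k\ge1$, the $k$-sets span at most $3k^{3/2}\sqrt{\log n}$ different numbers of edges.

Deleting a $k$-set $S$ destroys exactly $k(n/2-1)-e(G[S])$ edges. Put $k_0=\lfloor\ell(n)/(100n)\rfloor$. Deleting at most $k_0$ vertices produces at most
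$$1+3k_0^{5/2}\sqrt{\log n}\le k_0n/100$$
different sizes. Deleting more than $k_0$ vertices destroys more than $k_0n/5$ edges. So at least $k_0n/10=\Omega(\ell(n))$ integers in $[e(G)-k_0n/5,\,e(G)]$ are missing from $\Phi(G)$.

For odd $n$, add an isolated vertex to the example on $n-1$ vertices. ∎

## 7. Proof of Theorem 2

Put $\lambda=\delta/100$, so that $h\le n^{1-100\lambda}$. Fix an integer $x$ with
$$n^{-\lambda/2}e(G)\le x\le(1-n^{-\lambda/2})e(G).$$

### A set of vertices with comparable slopes

At most $h(n^\delta/4+1)\le n/2$ vertices have degree less than $n^\delta/4$. So for some $d\ge n^\delta/4$, the set $V_d$ of vertices with degree in $[d,2d)$ has size at least $n/(4\log n)$.

Sample $V_d$ at rate $n^{-\lambda}$. By Chernoff's bound, we obtain $Z\subseteq V_d$ with $n^{1-2\lambda}\le|Z|\le2n^{-\lambda}|V_d|$ such that $G[Z]$ has maximum degree at most $4n^{-\lambda}d$. At most $2d|Z|\le8n^{-\lambda}e(G)$ edges meet $Z$.

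Give the vertices outside $Z$ independent uniform labels in $[0,1]$. Let $U_s$ be the set of those with label at most $s$. We can fix distinct labels such that:

- $e(G[U_{n^{-\lambda}}])\le2n^{-2\lambda}e(G)$;
- for all $s\in[n^{-\lambda},1]$, every vertex of $Z$ has between $sd/2$ and $3sd$ neighbours in $U_s$.

The first property has probability at least $1/2$, by Markov's inequality. The second has probability $1-o(1)$, by Chernoff's bound at multiples of $1/n$ and monotonicity in $s$.

The value $F(\mathbf 1_{U_s}+\frac12\mathbf 1_Z)$ is below $x$ at $s=n^{-\lambda}$ and above $x$ at $s=1$. Its jumps are at most $n$. Fix $s\in[n^{-\lambda},1]$ such that $p^*=\mathbf 1_{U_s}+\frac12\mathbf 1_Z$ satisfies $|F(p^*)-x|\le n$. Put $\Lambda=sd/2\ge n^{98\lambda}$.

From now on we change only coordinates in $Z$. Every $q\in[0,1]^V$ agreeing with $p^*$ off $Z$ satisfies
$$\Lambda\le(Aq)_v\le14\Lambda\qquad(v\in Z).\tag{3}$$
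This has the following consequence.

> **(B)** Prescribe values in $[0,1]$ on $o(|Z|)$ vertices of $Z$, and let $y=x+o(\Lambda|Z|)$. Then the rest of $Z$ can be given $0/1$ values so that $|F-y|\le n$.

Indeed, by (3), giving the rest of $Z$ the value $0$ makes $F<y$, and giving it the value $1$ makes $F>y$. Now change one coordinate at a time.

Choose disjoint $X_0,Y\subseteq Z$ with $|X_0|=\lceil n^{1-5\lambda}\rceil$ and $|Y|=\lceil n^{1-3\lambda}\rceil$.

### Case 1: $X_0$ satisfies condition (i) of Proposition 8

Put $X=X_0$ and $m=|X|$. By (B), choose $p_0$ equal to $\frac12$ on $X$, equal to $1$ on $Y$, and $0/1$-valued elsewhere, with
$$|F(p_0)-x-10\Lambda m|\le n.$$
Proposition 8 applies with $D=n$ and gives $Y',p,c$.

By (3), $|F(p)-F(p_0)|\le7\Lambda m$. Since $X$ has density at least $\eta$, (3) also gives $14\Lambda\ge\eta(m-1)$. Hence $n+|c|=o(\Lambda m)$, and so
$$x\le F(p)+c\le x+20\Lambda m.$$
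Change the coordinates in $Y'$ from $1$ to $0$ one at a time. Each step decreases $F$ by between $\Lambda$ and $n$, and $|Y'|\ge n^{1-4\lambda}>20m$. So some vector $q$ along the way has $|F(q)+c-x|\le n$. Proposition 8 gives $x\in\Phi(G)$.

### Case 2: condition (i) fails

On some set of at least $n^{1-7\lambda}$ vertices of $X_0$, either $G$ or its complement has density less than $\eta$. Discard the vertices of more than twice the average degree in this sparse graph. We obtain a set $X$ of size $m\ge n^{1-8\lambda}$ such that $G[X]$ or its complement has maximum degree at most $4\eta m$.

By (B), choose $p_0$ equal to $\frac12$ on $X$ and $0/1$-valued elsewhere, with $|F(p_0)-x|\le n$. Lemma 6 gives an absorber for $(X',\emptyset)$ with $|X'|=(1-o(1))m$. Let $p$ be its vector, $R\ge m/\log n$ its range, and $\kappa$ its offset. We have $|\kappa|\le m$.

Put $M=2\lfloor\eta m^2/n\rfloor$. Then $M\ge n^{1-17\lambda}$ and $M=o(m)$. Sorting $X'$ by $Ap$ gives $W\subseteq X'$ of size $M$ with
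$$\operatorname{osc}_W(Ap)=O(nM/m)=O(\eta m).$$
If $q\in[0,1]^V$ agrees with $p$ off $X'$, then the degree bound gives $\operatorname{osc}_W(A(q-p))\le4\eta m+1$. Therefore
$$\operatorname{osc}_W(Aq)=O(\eta m)=o(R).\tag{4}$$

By Lemma 3, the set $W$ satisfies the hypothesis of Lemma 9 with $T=\lfloor M/(128h)\rfloor\ge n^{82\lambda}$. Taking $k=M/2$, we obtain switches $u,v$ with disjoint supports in $W$ and
$$u^TAv=\Omega(M\sqrt T)\ge2n.$$
Let $S$ be the union of their supports.

Obtain $q_0$ from $p$ by setting all coordinates in $X'\setminus S$ to $1$. Then change these coordinates to $0$ one at a time. Only $o(m)$ vertices of $X$ lie outside $X'\setminus S$. So by (3), all fillings of $q_0$ have $F\ge x+\Lambda m/3$, and all fillings of the last vector have $F\le x-\Lambda m/3$.

Apply Lemma 10 with $y=x-\kappa$, using (4). It gives a vector $q$ that agrees with $p$ off $X'$, is $0/1$-valued on $X'$, and satisfies $|F(q)+\kappa-x|=o(R)$. By (A), $x\in\Phi(G)$. ∎
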